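\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,natbib}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\X}{\boldsymbol{X}}
\newcommand{\I}{\boldsymbol{I}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Ri}{\mathcal{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Pj}{\mathcal{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemmaA}{Lemma}
\renewcommand{\thelemmaA}{A.\arabic{lemmaA}}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\LARGE\bf Optimal Tests in Linear Regression\\[0.2cm] for Every Design}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
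The lasso's effective noise yields a test of the hypothesis $\beta^*=0$ in the linear model $Y=\X\beta^*+\varepsilon$. How much signal the best test needs has been known only for special designs. We determine it, up to universal constants, for every design and every set of alternatives. The answer is given by a quadratic program that involves only the inner products of the candidate signals, and the solution of the program defines an optimal test. The underlying theorem says that in Gaussian noise, the chi-square lower bound, optimized over the prior, never misses the detection threshold by more than a factor $\sqrt2$. This factor cannot be improved. We prove versions for composite null hypotheses, for an unknown noise level and, when the signal is bounded, for heteroskedastic noise with two moments. We apply them to sparse alternatives in correlated designs and to random designs with dependent covariates.
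\end{abstract}

\section{Introduction}

We study the linear model $Y=\X\beta^*+\varepsilon$, where $Y\in\R^n$, $\X\in\R^{n\times p}$, and $p$ may exceed $n$. \citet{LV} call $2\|\X^\top\varepsilon\|_\infty/n$ the lasso's effective noise and estimate its $(1-\alpha)$-quantile by a bootstrap fixed point $\hat\lambda_\alpha$. One of their two applications is inference: they reject $H_0:\beta^*=0$ if
\begin{equation}\label{eq:max}
\frac{2\|\X^\top Y\|_\infty}{n}>\hat\lambda_\alpha ,
\end{equation}
and they treat groups of coefficients in the same way after a projection. The critical value adapts to the correlations in the design and to heteroskedastic noise. The power need not adapt. The test is shown to be consistent when $\|\X^\top\X\beta^*\|_\infty/n$ is of larger order than $\sqrt{\log(n\vee p)/n}$, and on correlated designs it can miss signals that are easy to detect (Remark~\ref{rem:max}). This leaves a basic question. For a given design, which alternatives can be detected, and by which test?

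The answer is known for orthogonal designs \citep{IS,Baraud,CCT}, for designs with independent or weakly correlated entries \citep{ITV,ACP,Verzelen,CCCTW}, and for some specific correlation patterns \citep{KG}. In each case the upper bound comes from a statistic made for the problem at hand. The lower bounds all start from one method. Suppose that the noise is standard normal, and let $T\subset\R^n$ be the set of means $\X\beta$ under the alternative. Define
\begin{equation}\label{eq:energyintro}
\En(T)=\inf_\pi\sum_{\theta,\theta'}\pi_\theta\pi_{\theta'}\,e^{\ip{\theta}{\theta'}},
\end{equation}
where $\pi$ runs over the finitely supported distributions on $T$. We call $\En(T)$ the \emph{energy} of $T$. It equals one plus the smallest chi-square divergence between a mixture of alternatives and the null. Hence the minimax risk $\Ri(T)$, the smallest possible sum of the two worst-case error probabilities, is at least $1/\{2\En(T)\}$.

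A large chi-square divergence is usually regarded as inconclusive, since it may be caused by events that almost never occur. We show that a large energy is conclusive. For every $T\subset\R^n$ and every $c>\sqrt2$,
\begin{equation}\label{eq:mainintro}
\frac{1}{2\,\En(T)}\;\le\;\Ri(T)\;\le\;\frac{2}{\En(T/c)^{1-2/c^2}} ,
\end{equation}
and $\sqrt2$ cannot be replaced by a smaller number. No convexity, symmetry, sparsity or eigenvalue condition is involved. The upper bound is attained by a test built from the minimizer in \eqref{eq:energyintro}.

Our contributions concern three statistical problems.
\begin{enumerate}[label=(\roman*),leftmargin=0.85cm]
\item \textit{Sparse alternatives in a fixed design.} For every $\X$, every group of coefficients and every sparsity level, we express the minimax separation distance, up to universal constants, through the overlaps of the sparse directions (Proposition~\ref{prop:radius}). For one-sparse alternatives the formula can be evaluated by quadratic programming, and it has a closed form for all circulant correlation matrices (Proposition~\ref{prop:one}).

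\item \textit{Unknown noise.} We prove an analogue of \eqref{eq:mainintro} for Gaussian noise of unknown variance (Theorem~\ref{th:unknown}). We prove another one for bounded signals in independent, centered noise with bounded conditional variance (Theorem~\ref{th:free}). This class contains the noise model of \citet{LV}. Random sign multipliers remove the need for a variance bound, with a level guarantee in finite samples when the noise is symmetric (Proposition~\ref{prop:mult}).

\item \textit{Random designs.} For alternatives that are bounded with high probability, the detection rate of a random design with known law depends on that law only through its second moments (Proposition~\ref{prop:random}). Rates from the Gaussian sequence model thus carry over to dependent covariates and heavy-tailed noise.
\end{enumerate}

Section~\ref{sec:model} describes the models. Section~\ref{sec:test} introduces the test and states the main theorems, and Section~\ref{sec:app} contains the applications. All proofs are in the Appendix. The paper is theoretical and reports no simulations.

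\section{Model setting}\label{sec:model}

Let $Y=\X\beta^*+\varepsilon$, and write $X_1,\dots,X_n\in\R^p$ for the rows of $\X$. We consider three alternative sets of conditions.
\begin{enumerate}[label=(N\arabic*),leftmargin=1.2cm]
\item\label{N1} The design is fixed, and $\varepsilon\sim N(0,\sigma^2\I)$ with known $\sigma>0$.
\item\label{N2} The design is fixed, and $\varepsilon\sim N(0,\sigma^2\I)$ with unknown $\sigma>0$.
\item\label{N3} The pairs $(X_i,\varepsilon_i)$ are independent, and $X_i$ has a known law $\mu_i$. The noise satisfies $\ex[\varepsilon_i|X_i]=0$ and $\ex[\varepsilon_i^2|X_i]\le\sigma^2$ for a known $\sigma>0$, and is otherwise arbitrary.
\end{enumerate}
None of these conditions restricts the correlations in the design or relates $p$ to $n$. In \ref{N3} the $\mu_i$ may be point masses. This covers fixed designs, and also inference conditional on a design whose law is unknown.

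Under \ref{N1} and \ref{N2} we describe hypotheses by sets of standardized means $\theta=\X\beta^*/\sigma$. For nonempty $T_0,T_1\subset\R^n$, the minimax risk under \ref{N1} is
\[
\Ri_1(T_0,T_1)=\inf_\varphi\Big\{\sup_{\theta\in T_0}\ex_\theta\varphi+\sup_{\theta\in T_1}\ex_\theta(1-\varphi)\Big\},
\]
where $\varphi$ runs over all tests with values in $[0,1]$. We put $\Ri_1(T)=\Ri_1(\{0\},T)$. The risk $\Ri_2(T)$ under \ref{N2} is defined in the same way, with both suprema also taken over $\sigma$.

Under \ref{N3} we allow a general regression function, $Y_i=\sigma f(X_i)+\varepsilon_i$. The linear model corresponds to $f(x)=x^\top\beta^*/\sigma$. We write $\Ri_3(\F)$ for the minimax risk of testing $f=0$ against $f\in\F$, with both suprema also taken over the admissible noise distributions. We put $\ip{f}{g}_i=\int fg\,d\mu_i$, and we call $\F$ \emph{bounded} if $|f(X_i)|\le1$ almost surely for all $f\in\F$ and all $i$.

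\section{Testing by minimizing the energy}\label{sec:test}

\subsection{Definition of the test}

Each of the three models has a positive semidefinite kernel:
\[
K_1(\theta,\theta')=e^{\ip{\theta}{\theta'}},\qquad
K_2(\theta,\theta')=\int\ell_\theta\,\ell_{\theta'}\,d\omega,\qquad
K_3(f,g)=\prod_{i=1}^n\big(1+\ip{f}{g}_i\big).
\]
Here $\omega$ is the uniform distribution on the unit sphere of $\R^n$, and $\ell_\theta$ is the $\omega$-density of $(\theta+Z)/\|\theta+Z\|$ for $Z\sim N(0,\I)$. For $j=1,2,3$, the energy of a set $T$ is
\[
\En_j(T)=\inf_\pi\sum_{\theta,\theta'}\pi_\theta\pi_{\theta'}K_j(\theta,\theta'),
\]
with the infimum over finitely supported distributions on $T$. It is always at least $1$.

Under \ref{N1}, the test against a finite set $T$ is computed from $y=Y/\sigma$ as follows.
\begin{itemize}[leftmargin=1.6cm]
\item[Step 1:] Minimize $\sum_{\theta,\theta'\in T}\pi_\theta\pi_{\theta'}e^{\ip{\theta}{\theta'}/4}$ over probability vectors. This is a convex quadratic program. Let $\pi$ be a solution and $V=\En_1(T/2)$ its value.
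\item[Step 2:] Compute
\begin{equation}\label{eq:S1}
S_1(y)=\sum_{\theta,\theta'}\pi_\theta\pi_{\theta'}\exp\Big\{\frac{\ip{\theta}{\theta'}+\ip{\theta+\theta'}{y}}{4}-\frac{\|\theta+\theta'\|^2}{32}\Big\}.
\end{equation}
\item[Step 3:] Reject if $S_1(y)\ge V/\alpha$.
\end{itemize}
We show that this test has level at most $\alpha$ and type~II error at most $1/(\alpha V)$ at every point of $T$. Like \eqref{eq:max}, it uses the response only through $\X^\top Y$.

Under \ref{N3}, Step 1 uses the kernel $K_3(f/4,g/4)$ on $\F$, and \eqref{eq:S1} is replaced by
\begin{equation}\label{eq:S3}
S_3(y)=\sum_{f,g}\pi_f\pi_g\prod_{i=1}^n\Big\{1+\frac{y_i\{f(X_i)+g(X_i)\}}{16}+\frac{y_i^2f(X_i)g(X_i)+4\ip{f}{g}_i}{128}\Big\}.
\end{equation}
For infinite sets of alternatives, Lemma~\ref{lem:proj} takes the place of Step 1.

\subsection{Heuristic idea of the test}

Let $L$ be the likelihood ratio of the mixture of least energy, and let $V$ be that energy. Moving a little mass to any other alternative cannot lower the energy. Therefore
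\begin{equation}\label{eq:heur}
\ex_0L^2=V\qquad\text{and}\qquad\ex_\theta L\ge V\quad\text{for every alternative }\theta .
\end{equation}
So $L$ is at most of order $\sqrt V$ under the null, while its mean is at least $V$ under each alternative. This does not yet give a test, because the mean may come from a rare event.

Now suppose that the data are a constant factor less noisy than in the model for which $L$ was computed. We can add artificial noise to restore the original noise level, and average $L^2$ over that noise. The null mean of the average is still $V$. Under the alternative, the rare event no longer has to occur in the data, because the artificial noise can produce it. Its small probability is compensated by the square. Borell's reverse hypercontractive inequality makes this precise: the average is at least of order $V^2$ with high probability. The statistic \eqref{eq:S1} is this average.

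Under \ref{N3} we cannot simulate further noise from the unknown distribution. Instead we add two nonnegative variance terms per observation to the squared likelihood ratio, which gives \eqref{eq:S3}. They are chosen so that the reciprocal of the statistic is a supermartingale as the observations are revealed one by one.

\subsection{Theoretical analysis of the test}

The lower bounds are expressed through the decreasing function
\[
\Lambda(x)=\max\Big\{\frac1{2x},\;1-\frac{\sqrt{x-1}}{2}\Big\},\qquad x\ge1 .
\]
They are classical. The upper bounds are the contribution of this paper.

Our main theorem covers composite null hypotheses and all R\'enyi divergences of order $a\ge1$. Let $P_\pi=\sum_\theta\pi_\theta N(\theta,\I)$. Let $D_a(Q\|P)=(a-1)^{-1}\log\int(dQ/dP)^a\,dP$ for $a>1$, and let $D_1$ be the Kullback--Leibler divergence. Put
\[
D_a(T_0,T_1)=\inf D_a(P_{\pi_1}\|P_{\pi_0}),
\]
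where $\pi_0$ and $\pi_1$ run over the finitely supported distributions on $T_0$ and $T_1$.

\begin{theorem}\label{th:main}
Assume \ref{N1}, and let $T_0,T_1\subset\R^n$ be nonempty. For all $a\ge1$ and $c>\sqrt a$,
\begin{equation}\label{eq:renyi}
\frac12\,e^{-D_a(T_0,T_1)}\le\Ri_1(T_0,T_1)\le2\exp\Big\{-\Big(1-\frac{a}{c^2}\Big)D_a\Big(\frac{T_0}{c},\frac{T_1}{c}\Big)\Big\}.
\end{equation}
For every nonempty $T\subset\R^n$ and every $c>\sqrt2$,
\begin{equation}\label{eq:simple}
\Lambda\big(\En_1(T)\big)\le\Ri_1(T)\le2\,\En_1(T/c)^{-(1-2/c^2)} .
\end{equation}
\end{theorem}

Consider a sequence of testing problems. If the energy stays bounded, no test is consistent. If it diverges, some test is consistent once the signal is multiplied by any fixed $c>\sqrt2$. For $a=1$ any $c>1$ suffices, so the minimal Kullback--Leibler divergence locates the threshold for consistency with its exact constant.

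The composite case includes tests of one coefficient in the presence of a high-dimensional sparse nuisance vector. There, however, the divergence is no longer an explicit quadratic form.

\begin{prop}\label{prop:sharp}
Let $a>1$ and $0<c<\sqrt a$. There are sets $T_n\subset\R^n$ such that $D_a(\{0\},T_n/c)\to\infty$ and $\Ri_1(T_n)\to1$.
\end{prop}

The factor $\sqrt a$ is therefore the best possible. We next let the variance be unknown.

\begin{theorem}\label{th:unknown}
Assume \ref{N2} and $n\ge4$. Let $\mathcal C\subset\R^n$ contain a nonzero vector and be closed under multiplication by positive scalars. Put $T_\rho=\{\theta\in\mathcal C:\|\theta\|\ge\rho\}$. For every $\rho>0$,
\[
\Lambda\big(\En_2(T_\rho)\big)\le\Ri_2(T_\rho)\le6\,\En_2(T_{\rho/4})^{-1/3}.
\]
\end{theorem}

The main example is $\mathcal C=\{\X\beta:\|\beta\|_0\le k\}$. There is no restriction on $k$ or $\rho$. The theorem thus includes the regime $k\log(p/k)\gg n$, where \citet{Verzelen} found that an unknown variance changes the rates drastically.

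Our third theorem drops the Gaussian assumption.

\begin{theorem}\label{th:free}
Assume \ref{N3}, and let $\F$ be nonempty and bounded. Then
\[
\Lambda\big(\En_3(\F)\big)\le\Ri_3(\F)\le2\,\En_3(\F/4)^{-1/2}.
\]
\end{theorem}

If $|f|\le1/2$ on $\F$, the lower bound uses only noise that is bounded by $2\sigma$ and has conditional variance in $[3\sigma^2/4,\sigma^2]$. Such noise meets the conditions of \citet{LV}. Their assumption of more than four moments therefore does not improve the detection rate for these signals.

\begin{remark}\label{rem:scale}
For a fixed $\pi$, the sum defining $\En_3(t\F)$ is a polynomial in $t^2$ with constant term $1$ and nonnegative coefficients. Theorem~\ref{th:free} thus has the following consequence. If $\En_3(\F)\le2$, then $\Ri_3(t\F)\ge1-t/2$ for $0<t\le1$. If $\En_3(\F/t)\ge2$ for some $t\ge4$, then $\Ri_3(\F)\le8/t$. Detection sets in within a constant factor of the amplitude at which the energy crosses $2$.
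\end{remark}

The construction also respects polynomial degree. Let $\En_1^{\le D}$ be the energy for the kernel $\sum_{d=0}^D\ip{\theta}{\theta'}^d/d!$.

\begin{prop}\label{prop:degree}
Assume \ref{N1}. For every nonempty $T\subset\R^n$, every $D\ge1$ and every $c>\sqrt2$, there is a test of $\{0\}$ against $T$ that thresholds a polynomial of degree at most $2D$ and has risk at most $2\,\En_1^{\le D}(T/c)^{-(1-2/c^2)}$.
\end{prop}

For a fixed prior, the truncated sum is the squared norm of the low-degree likelihood ratio, whose boundedness is used as evidence of computational hardness \citep{KWB}. Proposition~\ref{prop:degree} goes in the other direction: if this norm is large for all priors on $T$, a low-degree test succeeds against $cT$. It does not assert that the coefficients of the polynomial are easy to find.

\subsection{Relationship of the test to existing methods}

Earlier work follows two lines.
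\begin{enumerate}[label=(\Alph*),leftmargin=0.85cm]
\item \textit{Statistics for particular problems.} These include maximum tests such as \eqref{eq:max} and that of \citet{Hill}, as well as chi-square statistics, thresholded sums and higher criticism. Their optimality is established under structural conditions on the design. For arbitrary classes of sets, \citet{ABDL} give upper and lower bounds that do not match in general. Their lower bound is the chi-square bound, so Theorem~\ref{th:main} shows that it has the right order for every class once the prior is optimized. \citet{Banks} observed a gap of $\sqrt2$ between first and second moment bounds in several spiked models. Theorem~\ref{th:main} shows that the optimized second moment bound never loses more.

\item \textit{General duality.} By the theorem of Kraft and Le Cam (Lemma~\ref{lem:classic}), the minimax risk is determined by the total variation distance between convex hulls. That distance is an $n$-dimensional integral which can rarely be evaluated. The energy depends only on the distribution of one inner product, and Propositions~\ref{prop:one} and~\ref{prop:random} rest on this difference. When both hypotheses are convex, optimal tests come from convex programming \citep{GJN}. Sparse alternatives are far from convex.
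\end{enumerate}

Several ingredients of our proofs are known. First-order conditions like \eqref{eq:heur} are standard in potential theory, and their Kullback--Leibler version underlies the growth-optimal e-values of \citet{GHK}. The inequality that we use in the Gaussian case is due to \citet{Borell}. Smoothing a test and then applying reverse hypercontractivity is the method by which \citet{LvHV} prove converse theorems in information theory. An optimized second moment bound is also known to be sharp for hitting probabilities of Markov chains \citep{BPP}. We are not aware of an earlier statement of \eqref{eq:renyi} or \eqref{eq:simple}.

The reverse hypercontractive inequality for product spaces \citep{MOS} resamples coordinates from the distribution of the data, which is unknown under \ref{N3}. Lemma~\ref{lem:step} replaces it in our argument.

\section{Statistical applications}\label{sec:app}

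\subsection{Sparse alternatives in a fixed design}\label{sec:fixed}

As in \citet{LV}, split the design as $\X=(\X_A,\X_B)$ and consider $H_{0,B}:\beta_B^*=0$, with $\beta_A^*$ unrestricted. The size of $A$ is arbitrary. Let $\Pj$ be the projection onto the orthogonal complement of the columns of $\X_A$, and suppose that $\Pj\X_B\ne0$. For $k\ge1$, let $U$ be the set of unit vectors of the form $\Pj\X_Bb$ with $\|b\|_0\le k$. Define
\[
G(\rho)=\inf_\pi\sum_{u,u'}\pi_u\pi_{u'}\cosh\big(\rho^2\ip{u}{u'}\big),\qquad
\rho_\circ=\sup\{\rho>0:G(\rho)\le2\},
\]
where $\pi$ runs over the finitely supported distributions on $U$. Thus $1/\rho_\circ^2$ is the smallest possible subexponential norm of the overlap of two independent sparse directions.

\begin{prop}\label{prop:radius}
Assume \ref{N1}. Then $0<\rho_\circ^2\le\sqrt{2\operatorname{rank}(\Pj\X_B)}$. The minimax risk of testing $H_{0,B}$ against
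\[
\|\beta_B^*\|_0\le k,\qquad\|\Pj\X_B\beta_B^*\|\ge t\,\sigma\rho_\circ
\]
is at least $1-t/2$ for $0<t<1$, and at most $2^{1-t^2/8}$ for $t>2$.
\end{prop}

Hence $\sigma\rho_\circ$ is the minimax separation distance for every design, with constants that depend on nothing. If $k$ is unknown, Theorem~\ref{th:main} can be applied to the union of the alternatives over $k$. It then determines, up to a constant factor, which sequences of separation distances one test can attain simultaneously.

For $k\ge2$, the set $U$ is a union of up to $\binom{|B|}{k}$ spheres, and we claim no efficient algorithm. For $k=1$, $G(\rho)$ is the value of a quadratic program in $|B|$ variables, and more can be said.

\begin{prop}\label{prop:one}
Let $k=1$ and $m=|B|$. Suppose that the columns of $\Pj\X_B$ are nonzero, and let $r_{jl}$ be their inner products after normalization to unit length.
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=0.85cm]
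\item If a second design has $|r'_{jl}|\ge|r_{jl}|$ for all $j,l$, then $\rho_\circ'\le\rho_\circ$.
\item If every row of the matrix $(|r_{jl}|)$ is a permutation of the same numbers $r_1\ge\dots\ge r_m$, then
\[
\frac12\min_{1\le l\le m}\frac{\log(em/l)}{r_l}\;\le\;\rho_\circ^2\;\le\;2\min_{1\le l\le m}\frac{\log(em/l)}{r_l},
\]
where a ratio with $r_l=0$ is infinite.
\end{enumerate}
\end{prop}

Part (a) is a comparison principle of Slepian type. Up to a constant, stronger correlations of either sign never make one-sparse detection harder. Part (b) applies to all circulant correlation matrices, with no assumption on their decay. For example, a common correlation $\kappa$ gives $\rho_\circ^2\asymp\min\{\log(em),1/\kappa\}$.

\begin{remark}\label{rem:max}
The test \eqref{eq:max} does not attain $\sigma\rho_\circ$ within any universal factor, even with the exact quantile of the effective noise. Take $A=\emptyset$, $p=k=2$, and the columns $v$ and $(v+\delta w)/\sqrt{1+\delta^2}$ for orthonormal $v,w$. Then $\rho_\circ^2\le2$. If $\X\beta^*=\sigma\rho w$ with $\rho$ fixed, then $\X^\top\X\beta^*\to0$ as $\delta\to0$. The power of \eqref{eq:max} therefore tends to $\alpha$, however large $\rho$ is.
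\end{remark}

\subsection{Random designs}

Let the rows of the design be identically distributed, with $\Sigma=\ex[X_1X_1^\top]$.

\begin{prop}\label{prop:random}
Assume \ref{N3} and $n\ge2$. Let $\mathcal B\subset\R^p$ be a nonempty set such that
\begin{equation}\label{eq:tail}
\ex\big[(X_1^\top\beta)^2\,\boldsymbol 1(|X_1^\top\beta|>\sigma)\big]\le\sigma^2n^{-3}\qquad\text{for all }\beta\in\mathcal B ,
\end{equation}
and put $T=\sqrt n\,\Sigma^{1/2}\mathcal B/\sigma\subset\R^p$. The minimax risk $\Ri_3$ of testing $\beta^*=0$ against $\beta^*\in\mathcal B$ satisfies
\[
\Lambda\big(e^{3/\sqrt n}\En_1(T)\big)-n^{-2}\le\Ri_3\le3\,\En_1(T/10)^{-1/2}+n^{-2}.
\]
\end{prop}

By Theorem~\ref{th:main}, the same energy governs Gaussian noise and a fixed design with Gram matrix $n\Sigma$. The two problems thus have the same detection rates, although for $p>n$ the sample covariance matrix can be far from $\Sigma$.

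Suppose, for instance, that $\pr\{|X_1^\top\beta|>s(\beta^\top\Sigma\beta)^{1/2}\}\le2e^{-s^2/M^2}$ for all $\beta$ and all $s>0$. By the Cauchy--Schwarz inequality, \eqref{eq:tail} holds whenever $\beta^\top\Sigma\beta\le c_M\sigma^2/\log n$, where $c_M>0$ depends only on $M$. Let $\rho_\circ$ be the radius of Section~\ref{sec:fixed} for the design $\Sigma^{1/2}$ and $A=\emptyset$, and consider
\[
\mathcal B_t=\Big\{\beta:\ \|\beta\|_0\le k,\ \ \frac{t^2\sigma^2\rho_\circ^2}{n}\le\beta^\top\Sigma\beta\le\frac{c_M\sigma^2}{\log n}\Big\}.
\]
If $\mathcal B_t$ is nonempty, Proposition~\ref{prop:random} together with \eqref{eq:radial} and \eqref{eq:jensen} in the Appendix gives $\Ri_3\ge1-t/2-o(1)$ for $t<1$, and $\Ri_3\le3\cdot2^{-t^2/200}+n^{-2}$ for $t>10$.

When $\Sigma$ has a bounded condition number, the rate is explicit. Adding independent Gaussian noise compares the observation $\beta+\Sigma^{-1/2}Z$ in both directions with the sequence model. The squared testing rate in that model is $k\log(1+p/k^2)$ for $k<\sqrt p$ and $\sqrt p$ otherwise \citep{CCT}. By Proposition~\ref{prop:radius}, $\rho_\circ^2$ has the same order. For the alternatives $\mathcal B_t$, this rate therefore holds with arbitrarily dependent sub-Gaussian covariates and heteroskedastic noise that has only two moments.

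\subsection{Calibration by multipliers}

The statistic \eqref{eq:S3} uses the variance bound $\sigma^2$. We now remove it. Let $\F$ be bounded, put $\F'=\{sf:s\in[1/2,1],f\in\F\}$, and fix $0<V<\En_3(\F'/4)$. When $\F$ is defined by a lower bound on the norm of a sparse signal, passing to $\F'$ only halves that bound. Build $S_3$ from the weights that Lemma~\ref{lem:proj}(b) provides for the kernel $K_3(f/4,g/4)$ on $\F'$ and the value $V$.

Let $e_1,\dots,e_n$ be independent random signs, and let $\bar S_3(y)=\ex_eS_3(e_1y_1,\dots,e_ny_n)$. This is \eqref{eq:S3} with the term linear in $y_i$ deleted from each factor. With $\hat\sigma^2=\|Y\|^2/n$ and $w(x)=\min(x,1/x)/4$, define
\[
W=\sum_{\nu\in2^{\mathbb Z}}w\Big(\frac{\nu}{\hat\sigma}\Big)\frac{S_3(Y/\nu)}{\bar S_3(Y/\nu)},
\]
and set $W=0$ if $Y=0$. The test rejects if $W\ge1/\alpha$.

\begin{prop}\label{prop:mult}
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=0.85cm]
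\item Suppose that $f=0$ and that, given the design, the $\varepsilon_i$ are independent and symmetric about zero. Then $\pr(W\ge1/\alpha)\le\alpha$.
\item Suppose that \ref{N3} holds with an unknown $\sigma$ and that $f\in\F$. Then for every $\kappa\in(0,1]$,
\[
\pr(W<1/\alpha)\le\sqrt{\frac{8}{\alpha\kappa V}}+\pr\big(\hat\sigma\notin[\kappa\sigma,\sigma/\kappa]\big).
\]
\end{enumerate}
\end{prop}

Part (a) needs no moments, and part (b) needs no symmetry. Suppose that the conditional variances are at least $c_\sigma^2>0$ and the fourth moments are bounded, as in \citet{LV}. Then the last probability is $O(1/n)$ for $\kappa=c_\sigma/(2\sigma)$, by Chebyshev's inequality. The lower bound of Theorem~\ref{th:free} uses symmetric noise under the null, so it applies to this setting as well. We do not treat nuisance coefficients under \ref{N3}.

\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

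\subsection*{Notation}

The vectors $Z$ and $Z'$ are independent and standard normal. We write $p_\theta$ for the density of $N(\theta,\I)$ and $L_\theta=p_\theta/p_0$, so that $\ex[L_\theta(Z)L_{\theta'}(Z)]=e^{\ip{\theta}{\theta'}}$. Where $\sigma$ is known, we take $\sigma=1$.

For kernels on a finite set, $K\preceq K'$ means that $K'-K$ is positive semidefinite. By Schur's theorem, entrywise products of positive semidefinite kernels are positive semidefinite and are monotone in each factor. In particular, if $\theta$ and $\theta'$ are independent with the same finitely supported law in an inner product space, then
\begin{equation}\label{eq:moments}
\ex\ip{\theta}{\theta'}^d\ge0\qquad\text{for all integers }d\ge0 .
\end{equation}
We also use that $\sum_{\nu\in2^{\mathbb Z}}w(\nu/x)\le1$ for every $x>0$.

\subsection*{Auxiliary results}

The first lemma collects classical facts. For (a), see \citet[Section~2.4]{Tsybakov}. For (b), see \citet{Kraft} or \citet[Section~16.4]{LeCam}. Part (c) is the Hunt--Stein theorem for the scale group \citep[Sections~6.5 and~8.5]{LR}, and part (d) is due to \citet{Borell}.

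\begin{lemmaA}\label{lem:classic}
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=0.85cm]
\item For every test of $P$ against $Q$, the sum of the error probabilities is at least $\frac12e^{-D_1(Q\|P)}$ and at least $\Lambda(e^{D_2(Q\|P)})$. Moreover, $D_1\le D_a$ for $a\ge1$.
\item For two families dominated by a $\sigma$-finite measure, the minimax risk is one minus the total variation distance between their convex hulls. It therefore equals the supremum of the minimax risks of their finite subfamilies.
\item Under \ref{N2}, for every test $\varphi$ there is a test $\psi$ that depends only on $Y/\|Y\|$ and satisfies $\inf_\sigma\ex_{\theta,\sigma}\varphi\le\ex_\theta\psi\le\sup_\sigma\ex_{\theta,\sigma}\varphi$ for all $\theta$.
\item For $g\ge0$, let $U_\eta g(z)=\ex\,g(\eta z+\sqrt{1-\eta^2}Z')$ and $\|g\|_s=(\ex\,g(Z)^s)^{1/s}$. If $r<0<s<1$ and $0\le\eta\le\sqrt{(1-s)/(1-r)}$, then $\|U_\eta g\|_r\ge\|g\|_s$.
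\end{enumerate}
\end{lemmaA}

\begin{lemmaA}\label{lem:proj}
Let $\Psi$ map a set $T$ into a Hilbert space. Let $K(\theta,\theta')=\ip{\Psi_\theta}{\Psi_{\theta'}}$, and suppose that the energy $\En$ of $T$ for this kernel is positive.
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=0.85cm]
\item The closed convex hull of $\Psi(T)$ contains an element $h$ with $\|h\|^2=\En$ and $\ip{h}{\Psi_\theta}\ge\En$ for all $\theta\in T$.
\item If $\Psi$ is bounded and $0<V<\En$, there are nonnegative weights $\pi$ on finitely many points of $T$ such that
\[
\sum_{\theta,\theta'}\pi_\theta\pi_{\theta'}K(\theta,\theta')\le V\qquad\text{and}\qquad\sum_{\theta'}\pi_{\theta'}K(\theta,\theta')\ge V\quad\text{for all }\theta\in T .
\]
If $T$ is finite, this also holds with $V=\En$ and $\pi$ a minimizing distribution.
\end{enumerate}
\end{lemmaA}

\begin{proof}
Let $h$ be the element of least norm in the closed convex hull. Then $\|h\|^2=\En$, and $\ip{h}{\Psi_\theta-h}\ge0$ by minimality. This proves (a) and the last claim of (b). If $\Psi$ is bounded, approximate $h$ by finite convex combinations $h'$. Both $\|h'\|^2$ and $b=\inf_\theta\ip{h'}{\Psi_\theta}$ converge to $\En$, so eventually $b>0$ and $b^2/\|h'\|^2\ge V$. The coefficients of $(V/b)h'$ are the required weights.
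\end{proof}

The next lemma turns moment bounds like \eqref{eq:heur} into error probabilities.

\begin{lemmaA}\label{lem:amp}
Let $g\ge0$ be measurable, $a>1$, $q>0$ and $c^2\ge a(1+q)$. Put $S(y)=\ex\,g(y/c+\sqrt{1-c^{-2}}Z')$. If $Y\sim N(c\theta,\I)$, then
\begin{equation}\label{eq:amp}
\ex S(Y)=\ex\,g(\theta+Z),\qquad
\ex S(Y)^{-q}\le\big\{\ex\,g(\theta+Z)^{1-1/a}\big\}^{-qa/(a-1)} .
\end{equation}
Suppose further that $c^2=a(1+q)$ and that, for some $V>0$,
\begin{equation}\label{eq:cert}
\ex\,g(\theta+Z)\le V\ \text{ on }T_0/c,\qquad\ex\,g(\theta+Z)^{1-1/a}\ge V\ \text{ on }T_1/c .
\end{equation}
Then some test of $T_0$ against $T_1$ that thresholds $S$ has risk at most $2V^{-(1-a/c^2)/(a-1)}$.
\end{lemmaA}

\begin{proof}
Write $Y=c\theta+Z$. Then $S(Y)=U_{1/c}[g(\theta+\cdot)](Z)$, which gives the identity in \eqref{eq:amp}. The inequality is Lemma~\ref{lem:classic}(d) with $s=1-1/a$ and $r=-q$.

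Under \eqref{eq:cert}, Markov's inequality bounds the two error probabilities of the test $\{S\ge t\}$ by $V/t$ and $t^qV^{-qa/(a-1)}$. Choose $t$ to make them equal. Their common value is $V^{-q/\{(1+q)(a-1)\}}$, and $q/(1+q)=1-a/c^2$.
\end{proof}

The last lemma is the substitute for Borell's inequality under \ref{N3}.

\begin{lemmaA}\label{lem:step}
Let $u$ be a fixed vector and $\xi$ a random vector in a finite-dimensional space with a positive semidefinite inner product. If $\ex\|\xi\|^2\le v<\infty$ and $\|u+\ex\xi\|>0$, then
\[
\ex\,\frac{1}{\|u+\xi\|^2+\|\xi\|^2+4v}\le\frac{1}{\|u+\ex\xi\|^2}.
\]
\end{lemmaA}

\begin{proof}
After passing to a quotient, the inner product is definite. Put $M=\|u+\ex\xi\|^2$ and $N=\|u\|^2/2+4v$. By the Cauchy--Schwarz inequality, $M\le(\|u\|+\sqrt v)^2\le9N/4$. Hence $N>0$, and
\begin{equation}\label{eq:MN}
M(M+4v)\le\frac94N\cdot\frac{13}{4}N\le8N^2 .
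\end{equation}
Let $Q(x)=\|u+x\|^2+\|x\|^2+4v=2\|z\|^2+N$, where $z=x+u/2$. The Hessian of $1/Q$ is $-4\I/Q^2+32zz^\top/Q^3$. Its largest eigenvalue is $(12Q-16N)/Q^3$. This expression is maximal at $Q=2N$, where it equals $1/N^2$. A Taylor expansion around $\ex\xi$ and \eqref{eq:MN} give
\[
\ex\frac1{Q(\xi)}\le\frac1{Q(\ex\xi)}+\frac{\ex\|\xi-\ex\xi\|^2}{2N^2}
\le\frac1{M+4v}+\frac{4v}{M(M+4v)}=\frac1M .\qedhere
\]
\end{proof}

\subsection*{Proof of Theorem \ref{th:main}}

The lower bounds follow from Lemma~\ref{lem:classic}(a), applied to mixtures, and from the identity $e^{D_2(\{0\},T)}=\En_1(T)$. By the same identity, the upper bound in \eqref{eq:simple} is a special case of that in \eqref{eq:renyi}. The case $a=1$ of \eqref{eq:renyi} follows from the case $a>1$ by using $D_a\ge D_1$ and letting $a\downarrow1$.

So let $a>1$. Passing to subsets can only increase $D_a$. By Lemma~\ref{lem:classic}(b), we may therefore assume that $T_0$ and $T_1$ are finite. For distributions $\pi_0$ on $T_0/c$ and $\pi_1$ on $T_1/c$, let
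\[
J(\pi_0,\pi_1)=\int p_{\pi_1}^a\,p_{\pi_0}^{1-a},
\]
where $p_\pi$ is the density of $P_\pi$. There is a constant $C$ such that all these mixture densities lie between $e^{-C(1+\|y\|)}p_0(y)$ and $e^{C(1+\|y\|)}p_0(y)$. Hence $J$ is continuous on the product of the two simplices and may be differentiated under the integral. Let $(\pi_0,\pi_1)$ be a minimizer, and put
\[
L=p_{\pi_1}/p_{\pi_0},\qquad V=J(\pi_0,\pi_1)=e^{(a-1)D_a(T_0/c,\,T_1/c)}.
\]
The derivative of $J$ in the direction of a point mass is nonnegative:
\begin{align*}
(1-a)\int L^a\,(p_\theta-p_{\pi_0})&\ge0\qquad\text{for }\theta\in T_0/c,\\
a\int L^{a-1}(p_\theta-p_{\pi_1})&\ge0\qquad\text{for }\theta\in T_1/c .
\end{align*}
Since $\int L^ap_{\pi_0}=\int L^{a-1}p_{\pi_1}=V$, the function $g=L^a$ satisfies \eqref{eq:cert}. Lemma~\ref{lem:amp} with $q=c^2/a-1$ gives the upper bound.

It remains to check the claims about Steps 1--3. Take $T_0=\{0\}$, $a=c=2$ and $L=\sum_\theta\pi_\theta L_{\theta/2}$. A Gaussian integration shows that the statistic of Lemma~\ref{lem:amp} is \eqref{eq:S1}. By \eqref{eq:amp}, $\ex_0S_1=V$ and $\ex_\theta S_1^{-1}\le V^{-2}$ on $T$. Markov's inequality gives the error bounds $\alpha$ and $1/(\alpha V)$. \qed

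\subsection*{Proof of Proposition \ref{prop:sharp}}

Choose $b\in(c^2/a,1)$ and put $\mu^2=2b\log n$. Let $T_n$ consist of the $n$ coordinate vectors multiplied by $\mu$. For every distribution $\pi$ on $T_n/c$,
\[
\ex\Big(\sum_\theta\pi_\theta L_\theta(Z)\Big)^a\ge\sum_\theta\pi_\theta^a\,e^{a(a-1)\mu^2/(2c^2)}\ge n^{(a-1)(ab/c^2-1)}\to\infty .
\]
Let $\bar L$ be the likelihood ratio of the uniform mixture on $T_n$. Under the null it is an average of $n$ independent variables with mean $1$. Choose $r\in(1,2]$ with $rb<1$. The inequality $\ex|\sum\zeta_j|^r\le2\sum\ex|\zeta_j|^r$ for independent centered variables \citep{vBE} gives
\[
\ex|\bar L(Z)-1|^r\le2^{1+r}n^{1-r}e^{r(r-1)\mu^2/2}=2^{1+r}n^{(r-1)(rb-1)}\to0 .
\]
Therefore $\Ri_1(T_n)\ge1-\frac12\ex|\bar L(Z)-1|\to1$. \qed

\subsection*{Proof of Theorem \ref{th:unknown}}

By Lemma~\ref{lem:classic}(c), it suffices to prove the lower bound for tests based on $Y/\|Y\|$. For these it follows from Lemma~\ref{lem:classic}(a).

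For the upper bound, let $V=\En_2(T_{\rho/4})$. Lemma~\ref{lem:proj}(a) in $L^2(\omega)$ gives a function $h\ge0$ with $\int h^2d\omega=V$ and $\int h\,\ell_\theta\,d\omega\ge V$ on $T_{\rho/4}$. Extend it by $h(y)=h(y/\|y\|)$. With $\hat\sigma^2=\|Y\|^2/n$ and $\gamma^2=3/(1+\rho^2/n)$, define
\[
S^{(\nu)}(y)=\ex\,h(y+\nu Z')^2,\qquad
S=\sum_{\nu\in2^{\mathbb Z}}w\Big(\frac{\nu}{\gamma\hat\sigma}\Big)S^{(\nu)}(Y).
\]
Under the null, $Y+\nu Z'$ is rotation invariant conditionally on $\|Y\|$. Hence $S^{(\nu)}(Y)$ has conditional mean $V$, and $\ex S\le V$.

Now let $Y=\sigma(\theta+Z)$ with $\theta\in T_\rho$. Put $\delta=\|\theta\|^2\ge\rho^2$ and $s^2=\ex\hat\sigma^2=\sigma^2(1+\delta/n)$. Let $\nu$ be the power of two in $[\gamma s,2\gamma s)$, and put $c^2=1+\nu^2/\sigma^2$. Since
\[
1\le\frac{1+\delta/n}{1+\rho^2/n}\le\frac{\delta}{\rho^2},
\]
we have $4\le c^2\le13\delta/\rho^2$. In particular, $\theta/c\in T_{\rho/4}$. As $h$ is scale invariant, $S^{(\nu)}(Y)$ is the statistic of Lemma~\ref{lem:amp} for $g=h^2$, evaluated at $Y/\sigma$. Taking $a=2$ and $q=1$ in \eqref{eq:amp} yields $\ex S^{(\nu)}(Y)^{-1}\le V^{-2}$.

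We next bound the weight of this term. The variable $\|Y\|^2/\sigma^2$ is a chi-square variable with $n+2N$ degrees of freedom, where $N$ is Poisson with mean $\delta/2$. As $n\ge4$,
\[
\ex\frac{\sigma^2}{\|Y\|^2}=\ex\frac1{n-2+2N}\le\min\Big\{\frac2n,\frac1\delta\Big\}\le\frac3{n+\delta}.
\]
Thus $\ex[s^2/\hat\sigma^2]\le3$, and
\[
\ex\,w\Big(\frac{\nu}{\gamma\hat\sigma}\Big)^{-1}\le4\,\ex\Big[\frac{2s}{\hat\sigma}+\frac{\hat\sigma}{s}\Big]\le4(2\sqrt3+1)<18 .
\]
The Cauchy--Schwarz inequality gives $\ex S^{-1/2}\le\sqrt{18}/V$. The test $\{S\ge V^{4/3}\}$ therefore has risk at most $(1+\sqrt{18})V^{-1/3}\le6V^{-1/3}$. \qed

\subsection*{Proof of Theorem \ref{th:free}}

For the lower bound, let $Y_i\in\{-1,1\}$ with $\pr(Y_i=y\,|X_i)=\{1+yf(X_i)\}/2$, for $f\in\F\cup\{0\}$. The noise is conditionally centered with variance $1-f(X_i)^2$, so \ref{N3} holds. The likelihood ratio of $f$ against $0$ is $\Psi_f=\prod_i\{1+Y_if(X_i)\}$, and $\ex_0[\Psi_f\Psi_g]=K_3(f,g)$. The bound follows from Lemma~\ref{lem:classic}(a).

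For the upper bound, fix $0<V<\En_3(\F/4)$. The map $f\mapsto\Psi_{f/4}$ is bounded, so Lemma~\ref{lem:proj}(b) gives weights $\pi$ on a finite set $\F_0\subset\F$ for the kernel $K_3(f/4,g/4)$. Let $S_3=S_3(Y)$ be the statistic \eqref{eq:S3}. Its $i$th factor is
\[
k_i(f,g)=\Big(1+\frac{Y_if(X_i)}{16}\Big)\Big(1+\frac{Y_ig(X_i)}{16}\Big)+\frac{Y_i^2f(X_i)g(X_i)}{256}+\frac{8\ip fg_i}{256}.
\]
This is a positive semidefinite kernel on $\F_0$, so $S_3\ge0$. We prove two statements, for every admissible noise distribution.
\begin{enumerate}[label=(\Roman*),leftmargin=0.9cm]
\item\label{I} Under the null, $\ex S_3\le V$.
\item\label{II} Under any $f^*\in\F$, $\ex S_3^{-1}\le V^{-2}$.
\end{enumerate}
They imply that the test $\{S_3\ge V^{3/2}\}$ has risk at most $2V^{-1/2}$. Letting $V\uparrow\En_3(\F/4)$ then proves the theorem.

\medskip
\noindent\textbf{Proof of \ref{I}.} Under the null, the terms linear in $Y_i$ have mean zero, and $\ex[Y_i^2|X_i]\le1$. Hence
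\[
0\preceq\ex k_i(f,g)\preceq1+\frac{10}{256}\ip fg_i\preceq1+\frac{\ip fg_i}{16}.
\]
By independence and Schur's theorem, $\ex S_3\le\sum_{f,g}\pi_f\pi_gK_3(f/4,g/4)\le V$.

\medskip
\noindent\textbf{Proof of \ref{II}.} Put $k_i^*(f,g)=(1+\ip{f^*}{f}_i/16)(1+\ip{f^*}{g}_i/16)$ and
\[
M_i=\sum_{f,g}\pi_f\pi_g\prod_{j\le i}k_j(f,g)\prod_{j>i}k_j^*(f,g),\qquad0\le i\le n .
\]
Then $M_n=S_3$ and $M_0=\{\sum_g\pi_gK_3(f^*/4,g/4)\}^2\ge V^2$. It suffices to show that $1/M_i$ is a supermartingale.

Condition on the first $i-1$ observations. On the functions from $\F_0$ to $\R$, define the positive semidefinite quadratic form
\[
\|x\|^2=\sum_{f,g}\pi_f\pi_g\,x(f)x(g)\prod_{j<i}k_j(f,g)\prod_{j>i}k_j^*(f,g).
\]
It does not depend on $(X_i,Y_i)$. Let $u$ be the constant function $1$, let $b(f)=f(X_i)/16$, and put $\xi=Y_ib$ and $v=2\ex\|b\|^2$, with expectations taken over $(X_i,Y_i)$. Since $\ex[Y_i^2|X_i]\le2$, we have $\ex\|\xi\|^2\le v$. Moreover, $(\ex\xi)(f)=\ip{f^*}{f}_i/16$. Therefore
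\[
M_{i-1}=\|u+\ex\xi\|^2,\qquad M_i=\|u+\xi\|^2+\|\xi\|^2+4v .
\]
By Lemma~\ref{lem:step}, the conditional mean of $1/M_i$ is at most $1/M_{i-1}$ whenever $M_{i-1}>0$. Induction shows that all $M_i$ are almost surely positive and that $\ex M_n^{-1}\le M_0^{-1}\le V^{-2}$. \qed

\subsection*{Proof of Proposition \ref{prop:degree}}

Let $\Psi_\theta$ be the projection of $L_\theta$ onto the polynomials of degree at most $D$ in $L^2(N(0,\I))$. The Hermite expansion of $L_\theta$ gives $\ip{\Psi_\theta}{\Psi_{\theta'}}=\sum_{d\le D}\ip{\theta}{\theta'}^d/d!$. Put $V=\En_1^{\le D}(T/c)$. By Lemma~\ref{lem:proj}(a), there is a polynomial $h$ of degree at most $D$ with $\ex h(Z)^2=V$ and
\[
\ex|h(\theta+Z)|\ge\ip{h}{L_\theta}=\ip{h}{\Psi_\theta}\ge V\qquad\text{on }T/c .
\]
Apply Lemma~\ref{lem:amp} with $g=h^2$, $a=2$ and $q=c^2/2-1$. The resulting statistic is a polynomial of degree at most $2D$. \qed

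\subsection*{Proof of Proposition \ref{prop:radius}}

Let $T_\rho=\{su:s\ge\rho,\,u\in U\}$, and let $T$ be any set with $\rho U\subset T\subset T_\rho$. We first show that
\begin{equation}\label{eq:radial}
\En_1(T)=G(\rho).
\end{equation}
By \eqref{eq:moments}, every prior on $T$ satisfies $\ex e^{\ip\theta{\theta'}}\ge\ex\cosh\ip\theta{\theta'}$. The right side does not increase when each $\theta$ is replaced by $\rho\theta/\|\theta\|$, so $\En_1(T)\ge G(\rho)$. Conversely, $U=-U$. Symmetrizing a prior on $\rho U$ leaves $\ex\cosh\ip\theta{\theta'}$ unchanged and makes it equal to $\ex e^{\ip\theta{\theta'}}$. This proves \eqref{eq:radial}.

The function $G$ is nondecreasing and at most $\cosh\rho^2$, so $\rho_\circ>0$. Let $d=\operatorname{rank}(\Pj\X_B)$. The matrix $\ex[uu^\top]$ has trace $1$ and rank at most $d$, whence $\ex\ip u{u'}^2\ge1/d$. Thus $G(\rho)\ge1+\rho^4/(2d)$ and $\rho_\circ^2\le\sqrt{2d}$.

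By \eqref{eq:radial} and Jensen's inequality, $G(t\rho)\le G(\rho)^{t^2}$ for $t\le1$ and $G(t\rho)\ge G(\rho)^{t^2}$ for $t\ge1$. Approaching $\rho_\circ$ from below and from above gives
\begin{equation}\label{eq:jensen}
G(t\rho_\circ)\le2^{t^2}\ \text{ for }t<1,\qquad G(t\rho_\circ)\ge2^{t^2}\ \text{ for }t>1 .
\end{equation}

For the lower bound, take $\beta^*=0$ under the null. Under the alternative, choose $\beta_A^*$ such that $\X\beta^*=\Pj\X_B\beta_B^*$. The risk is then at least $\Lambda(G(t\rho_\circ))\ge1-\frac12(2^{t^2}-1)^{1/2}\ge1-t/2$.

For the upper bound, note that $\Pj Y$ has mean $\Pj\X_B\beta_B^*$ and standard normal noise in the range of $\Pj$, whatever $\beta_A^*$ is. Apply \eqref{eq:simple} in that space with $c=2$. By \eqref{eq:radial} and \eqref{eq:jensen}, the risk is at most $2G(t\rho_\circ/2)^{-1/2}\le2^{1-t^2/8}$. \qed

\subsection*{Proof of Proposition \ref{prop:one}}

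For $k=1$, $G(\rho)$ is the minimum of $\sum_{j,l}\pi_j\pi_l\cosh(\rho^2r_{jl})$ over probability vectors. This is nondecreasing in each $|r_{jl}|$, which proves (a).

In (b), the matrix $(\cosh(\rho^2r_{jl}))$ is positive semidefinite and has constant row sums. The uniform vector is therefore a minimizer, and $G(\rho)=m^{-1}\sum_l\cosh(\rho^2r_l)$. Let $b=\min_l\log(em/l)/r_l$. If $G(\rho)\le2$, then $(l/m)e^{\rho^2r_l}\le4$ for every $l$. Hence $\rho^2r_l\le\log(4m/l)\le2\log(em/l)$, and $\rho_\circ^2\le2b$. If $\rho^2=b/2$, then
\[
G(\rho)\le\frac1{2m}\sum_{l=1}^m\Big(\sqrt{\frac{em}{l}}+\sqrt{\frac{l}{em}}\Big)\le\sqrt e+\frac1{2\sqrt e}<2 ,
\]
so that $\rho_\circ^2\ge b/2$. \qed

\subsection*{Proof of Proposition \ref{prop:random}}

For $f(x)=x^\top\beta$ with $\beta\in\mathcal B$, let $\tilde f=f\,\boldsymbol 1(|f|\le1)$, and let $\tilde\F$ be the set of these truncated functions. By \eqref{eq:tail}, samples generated from $f$ and $\tilde f$ with the same design and noise coincide with probability at least $1-n^{-2}$. Hence
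\begin{equation}\label{eq:couple}
|\Ri_3-\Ri_3(\tilde\F)|\le n^{-2}.
\end{equation}
In $L^2(\mu_1)$ we have $\|f-\tilde f\|\le n^{-3/2}$ and $\|\tilde f\|\le1$. If $\theta,\theta'\in T$ correspond to $f,g$, then $\ip\theta{\theta'}=n\ip fg_1$, and so
\begin{equation}\label{eq:close}
\big|n\ip{\tilde f}{\tilde g}_1-\ip\theta{\theta'}\big|\le3/\sqrt n .
\end{equation}
As $(1+x)^n\le e^{nx}$ for $x\ge-1$, it follows that $\En_3(\tilde\F)\le e^{3/\sqrt n}\En_1(T)$. Theorem~\ref{th:free} and \eqref{eq:couple} give the lower bound.

For the upper bound, draw $\tilde f$ and $\tilde g$ independently from a finitely supported prior, and put $x=\ip{\tilde f}{\tilde g}_1/16$. We claim that
\begin{equation}\label{eq:binom}
\ex(1+x)^n\ge\ex\,e^{nx/6}.
\end{equation}
Expand both sides in the moments $m_d=\ex x^d$. These are nonnegative by \eqref{eq:moments}, and $m_d\le m_2$ for $d\ge2$. For $1\le d\le n$ we have $\binom nd\ge(n/d)^d\ge(n/6)^d/d!$. For $d=2$ the difference of the two coefficients is at least $n^2/4-n^2/72>1/2$. The terms with $d>n$ on the right of \eqref{eq:binom} sum to at most $m_2\sum_{d>n}2^{-d}\le m_2/4$. This proves the claim.

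By \eqref{eq:binom}, \eqref{eq:moments} and \eqref{eq:close},
\[
\ex(1+x)^n\ge\ex\exp\big\{n\ip{\tilde f}{\tilde g}_1/100\big\}\ge e^{-3/100}\,\En_1(T/10).
\]
Taking the infimum over priors bounds $\En_3(\tilde\F/4)$ from below. Theorem~\ref{th:free} and \eqref{eq:couple} complete the proof. \qed

\subsection*{Proof of Proposition \ref{prop:mult}}

We have $S_3\ge0$ and $\bar S_3\ge(\sum_f\pi_f)^2>0$. For (a), condition on the design and on $|Y_1|,\dots,|Y_n|$. This fixes $\hat\sigma$ and $\bar S_3(Y/\nu)$, and $S_3(Y/\nu)$ has conditional mean $\bar S_3(Y/\nu)$. Hence $\ex W\le1$, and Markov's inequality applies.

For (b), let $\nu$ be the power of two in $[\sigma,2\sigma)$ and put $y=Y/\nu$. Then $y$ satisfies \ref{N3} with variance bound $1$ and regression function $(\sigma/\nu)f\in\F'$. Statement \ref{II} in the proof of Theorem~\ref{th:free} gives $\ex S_3(y)^{-1}\le V^{-2}$. Since $\ex[y_i^2|X_i]\le2$, the mean of the $i$th factor of $\bar S_3(y)$ is bounded in the order $\preceq$ by $1+12\ip fg_i/256$, and hence by $1+\ip fg_i/16$. As in the proof of \ref{I}, $\ex\bar S_3(y)\le V$. The Cauchy--Schwarz inequality yields
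\[
\ex\big\{\bar S_3(y)/S_3(y)\big\}^{1/2}\le V^{-1/2}.
\]
If $\hat\sigma\in[\kappa\sigma,\sigma/\kappa]$, then $w(\nu/\hat\sigma)\ge\kappa/8$. On this event, $W<1/\alpha$ implies $\bar S_3(y)/S_3(y)>\alpha\kappa/8$. By Markov's inequality, the latter has probability at most $\sqrt{8/(\alpha\kappa V)}$. \qed

\end{document}
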